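\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{indentfirst}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1:}}
\newcommand{\pfclaim}[1]{\smallskip\noindent{\bf Proof of Claim #1.}}

\begin{document}

\title{The Erd\H{o}s--Gy\'arf\'as conjecture for large 3-connected cubic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Erd\H{o}s and Gy\'arf\'as conjectured that minimum degree three forces a cycle whose length is a power of two.
We prove this conjecture for all but finitely many 3-connected cubic graphs.
More generally, we show that for every $K$, every sufficiently large 3-connected cubic graph without 4-cycles contains cycles of all even lengths in an interval $[\ell,K\ell]$ with $\ell\ge K$.
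Both results survive the deletion of an arbitrary edge.
Consequently, every cubic counterexample to the conjecture has a set of boundedly many vertices that is joined to the rest of the graph by at most two edges.
\end{abstract}

\section{Introduction}

\noindent
A basic problem in graph theory is to decide which cycle lengths are forced by a lower bound on the degrees.
For arithmetic progressions of lengths, the answers are now very precise.
Bondy and Vince \cite{BV} showed that minimum degree three gives two cycles whose lengths differ by one or two, and Verstra\"ete \cite{V00} and Fan \cite{Fan} obtained progressions whose length is linear in the degree.
Liu and Ma \cite{LM} found the optimal number of consecutive even lengths and proved Thomassen's conjectures on lengths modulo $k$ for even $k$.
Gao, Huo, Liu and Ma \cite{GHLM} settled these conjectures for all $k$, and Luo, Ma and Zhao \cite{LMZ} proved Dean's conjecture on lengths divisible by $k$ for $k\ge 6$.

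These theorems do not say where the progression lies, so they cannot produce a cycle whose length belongs to a prescribed sparse set.
The best known question of this kind, with which the paper \cite{LM} ends, is the following.

\begin{conjecture}[Erd\H{o}s and Gy\'arf\'as, see \cite{Erd}]\label{conj:EG}
If $G$ has minimum degree at least three, then $G$ has a cycle of length $2^k$ for some integer $k$.
\end{conjecture}

After work of Verstra\"ete \cite{V05} and of Sudakov and Verstra\"ete \cite{SV} on unavoidable sets of lengths, Liu and Montgomery proved that a large constant average degree suffices.

\begin{theorem}[Liu and Montgomery \cite{LiuMont}]\label{thm:LM}
If $d$ is sufficiently large and $G$ has average degree $d$, then for some $\ell\ge d/(10\log^{12}d)$, $G$ has cycles of all even lengths in $[\log^8\ell,\ell]$.
\end{theorem}

Much less is known when the degrees are small.
Heckman and Krakovski \cite{HK} proved Conjecture \ref{conj:EG} for 3-connected cubic planar graphs by discharging, and Culus \cite{Culus} transferred their result to projective-planar embeddings of large width.
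The conjecture also holds for $P_8$-free graphs \cite{GS}, for Cayley graphs of odd order \cite{Bur}, and for cubic graphs on at most 48 vertices \cite{DD}.
For arbitrary 3-connected cubic graphs, the closest result we know is due to Lyngsie and Merker \cite{LyM}: for each odd $k$, all sufficiently large such graphs have cycles of every length modulo $k$.

\subsection{Cycles whose length is a power of two}

\noindent
Our first theorem shows that Conjecture \ref{conj:EG} has at most finitely many 3-connected cubic counterexamples.

\begin{theorem}\label{thm:power}
There is an integer $n_0$ such that if $G$ is a 3-connected cubic graph on at least $n_0$ vertices and $e\in E(G)$, then $G-e$ contains a cycle whose length is a power of two.
\end{theorem}

The freedom to delete an edge gives information on cubic graphs of any connectivity.

\begin{theorem}\label{thm:cut}
Every cubic counterexample to Conjecture \ref{conj:EG} has a nonempty set of fewer than $n_0$ vertices that is left by at most two edges.
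\end{theorem}

\noindent
Our proof passes to a limit and gives no value for $n_0$.
Thus Conjecture \ref{conj:EG} itself remains open, even for cubic graphs.

\subsection{Intervals of even cycle lengths}

\noindent
Throughout the paper, $K\ge 2$ is fixed.
We call a graph {\em $K$-rich} if for some $\ell\ge K$ it has cycles of all even lengths in $[\ell,K\ell]$.
Theorem \ref{thm:LM} shows that graphs of large average degree are $K$-rich.
Our main result, from which Theorem \ref{thm:power} follows, reaches the same conclusion at degree three.

\begin{theorem}\label{thm:main}
Let $G$ be a 3-connected cubic graph whose order is sufficiently large in terms of $K$, and let $e\in E(G)$.
If $G-e$ has no 4-cycle, then $G-e$ is $K$-rich.
\end{theorem}

The hypothesis on 4-cycles is necessary.
Arrange $m\ge3$ copies of $K_{2,2}$ cyclically, and match the second side of each copy to the first side of the next.
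In this 3-connected cubic graph, every cycle length divisible by four equals $4$ or lies in $[2m,4m]$.
The connectivity cannot be lowered either: in a cubic ring of $m$ copies of the Petersen graph minus an edge, all cycle lengths lie in $[5,9]\cup[5m,9m]$.
Finally, $\ell$ cannot be prescribed, since Merker \cite{Mer} constructed, for every even $k\ge4$, infinitely many 3-connected cubic graphs with no cycle length in $[k,2k+1]$.

\subsection{Notation and organization}

\noindent
Graphs are simple unless stated otherwise.
The length of a path or cycle $P$ is $|P|$, and $P[u,v]$ is the subpath between $u$ and $v$.
We write $d(u,v)$ for distance, $B(v,r)$ for the ball of radius $r$ about $v$, and $\partial X$ for the set of edges leaving a vertex set $X$.
A {\em double ray} is a two-way infinite path; once oriented, it has left and right {\em tails}.
A {\em bridge} of a subgraph $H$ is either an edge outside $H$ with both ends in $H$, or a component of $G-V(H)$ together with its edges to $H$.
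We omit floors and ceilings that do not matter.

Like the necklaces of \cite{LyM} and the adjusters of \cite{LiuMont}, our cycles pass through many small subgraphs in which their lengths can be changed independently.
These subgraphs are constructed in Section \ref{sec:reroute}.
The main difficulty is to change the length by a factor $K$ as well.
In Sections \ref{sec:trees} and \ref{sec:long} we show that, in a counterexample to Theorem \ref{thm:main}, few disjoint paths lead far away from a long cycle.
In Section \ref{sec:limit} we view the graph from a random vertex of a long cycle.
We prove that if the cycle cannot be shortened locally, then in the limit it is a single geodesic line with profitable detours at arbitrarily large scales, and that this is impossible.
Hence a longest cycle can be shrunk by any constant factor in small steps.
Section \ref{sec:proofs} completes the proofs, and Section \ref{sec:remarks} lists some open problems.

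\section{Rerouting one or two paths}\label{sec:reroute}

\noindent
We begin with the arithmetic.
A finite set $A$ of integers is {\em $(r,\rho)$-flexible} if for every real $g\in[1,\rho]$ there is an integer $g'\in[g/r,g]$ such that $2g'$ is a sum of at most $r$ elements of $A-A$.
A {\em run} is an arithmetic progression with common difference two.

\begin{lemma}\label{lem:sum}
Let $r,W\ge2$ and $1\le\rho\le W$ be integers.
There is $q=O((r\log W)^7)$ such that the following holds for $j\ge q$.
If $A_1,\dots,A_j\subseteq[0,W]$ are $(r,\rho)$-flexible, then $A_1+\dots+A_j$ contains a run of at least $\rho j/q$ terms in each parity class that it meets.
\end{lemma}

\begin{proof}
We first show that, for a suitable $b=O(r^7\log^3W)$ and each integer $1\le g\le\rho$, the sum of any $b$ of the sets has two elements differing by $2g$.
In each set keep only the $O(r\log W)$ elements that witness flexibility at powers of two.
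Choose one element from each uniformly and independently, let $X$ be their sum, and put $\varphi(\alpha)=\mathbb{E}e^{2\pi i\alpha X}$.
Then $\int_0^1|\varphi|^2\ge 1/(bW+1)$ by Parseval's identity.

Let $\theta=\|2\alpha\|$, where $\|\cdot\|$ is the distance to the nearest integer.
Suppose that $\theta\ge1/(7g)$.
Flexibility at the largest power of two not exceeding $\max\{1,1/(7\theta)\}$ gives $g'$ with $\|2g'\alpha\|\ge 1/(14r)$.
So each set has a difference $a$ with $\|a\alpha\|\ge1/(14r^2)$, and
\[
|\varphi(\alpha)|^2\le\exp\big(-\Omega(b/(r^6\log^2W))\big)<\frac{1}{3(bW+1)}.
\]
If $\theta<1/(7g)$, then $\cos(4\pi g\alpha)>1/2$.
Hence $\int_0^1|\varphi(\alpha)|^2\cos(4\pi g\alpha)\,d\alpha>0$.
This integral is the probability that the difference of two independent copies of $X$ equals $2g$, which proves the assertion.

Now split the sets into groups of size $b$.
Using $g=1,2,4,\dots$ in the first $1+\lfloor\log_2\rho\rfloor$ groups gives a run of more than $\rho$ terms, and each further group adds $\rho$ terms.
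If some $A_i$ contains both parities, we set it aside beforehand and use it to choose the parity of the run.
Otherwise the whole sum lies in one parity class.
\end{proof}

In the rest of this section, graphs have maximum degree at most three.
A {\em linkage} consists of one oriented finite path, or of one or two disjoint oriented double rays; these are its {\em strands}.
To {\em reroute} it, choose a finite subpath of each strand and replace these subpaths by disjoint paths that avoid the rest of the strands and lead from the first vertices to the last vertices, in either pairing.
The change in the number of edges is the {\em increment}.

Let $H$ consist of the strands and finitely many other edges, with an acyclic orientation extending that of the strands.
Let $\widehat H$ be obtained by reversing the strands.
A path $R$ that meets $H$ exactly in its two ends $u,v$ is a {\em pivot} for $H$ if
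\begin{itemize}
\item $H$ has no directed path between $u$ and $v$ in either direction, and
\item one strong component of $\widehat H$ meets every strand and contains $u$, $v$ and all edges of $H$ outside the strands.
\end{itemize}
The simplest pivot is the middle path of a theta graph, as used in \cite{LyM}.
The advantage of the general definition is that pivots can be split.

\begin{lemma}\label{lem:pivot}
Let $R$ be a pivot for $H$ with ends $u,v$.
\begin{enumerate}
\item[(a)] If $H\cup R$ has $b$ vertices of degree three, then $2|R|$ is a signed sum of at most $2b+2$ increments of reroutings inside $H\cup R$.
\item[(b)] If a path $S$ joins an inner vertex $c$ of $R$ to $H$ and meets $H\cup R$ only in its ends, then $R[c,v]$ is a pivot for some orientation of $H\cup S\cup R[u,c]$. The same holds with $u$ and $v$ exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Give strand edges weight $-1$ and all other edges weight $1$.
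Regard the strands as a flow and augment it along a directed cycle of $\widehat H$.
As $H$ is acyclic with maximum degree at most three, the result is a rerouting, and its increment is the weight of the cycle.
Take directed paths in $\widehat H$ from $u$ to $v$ and from $v$ to $u$, of weights $w$ and $w'$.
Either orientation of $R$ keeps $H\cup R$ acyclic, so $|R|+w$ and $|R|+w'$ are increments.
The two paths form a closed walk of weight $w+w'$, which splits into at most $2b$ directed cycles.

(b) Let $z$ be the end of $S$ in $H$, and let $D$ be the strong component in the definition.
By the degree bound, $z\notin\{u,v\}$.
If $z\in D$, then $H$ cannot have directed paths both from $z$ to $\{u,v\}$ and from $\{u,v\}$ to $z$.
If $z\notin D$, then $z$ lies on a strand before or after $D$.
So, up to reversing all orientations, $z$ reaches $D$ in $\widehat H$ but does not reach $\{u,v\}$ in $H$.
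Orient $R[u,c]\cup S$ from $u$ to $z$.
The orientation remains acyclic, the new edges join the strong component, and there is no directed path between $c$ and $v$.
\end{proof}

A finite acyclic digraph is {\em bipolar} if it has a unique source $x$ and a unique sink $y$.
An ear decomposition shows that any oriented path in a finite 2-connected graph extends to a bipolar orientation with the ends of the path as source and sink.
We need the following fact.

\begin{quote}
$(\ast)$ In a bipolar digraph without a cut-edge, reversing a directed $x$--$y$ path yields a strongly connected digraph.
\end{quote}

\noindent
Indeed, suppose that no edge leaves a nonempty proper set $X$ after the reversal.
Before the reversal, no path edge enters $X$ and only path edges leave it, so at most one edge leaves $X$.
If none does, then $X$ contains $y$, the whole path, and hence everything.
If exactly one does, then every vertex of $X$ reaches it and every other vertex is reached from it, so by acyclicity it is a cut-edge.

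We also use a descendant of the path theorems in \cite{Fan,LM,GHLM}.

\begin{theorem}[Chiba, Ota and Yamashita \cite{COY}]\label{thm:COY}
Let $x,y$ be distinct vertices of a 2-connected graph on at least four vertices.
If at most one vertex other than $x,y$ has degree less than three, then there are two $x$--$y$ paths whose lengths differ by one or two.
\end{theorem}

A {\em window} for a linkage is a finite connected subgraph that meets each strand in a subpath, and in which the increments of reroutings generate a group containing $2$.
For windows on at most $s$ vertices, the sets of attainable lengths are $(r,1)$-flexible with $r=r(s)$.
So by Lemma \ref{lem:sum}, $j$ disjoint such windows give a run of $\Omega_s(j)$ even increments.

We say that a double ray $P$ {\em dominates} $G$ if, for every finite set $X$, each infinite component of $G-X$ contains a tail of $P$.

\begin{lemma}\label{lem:window}
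Let $G$ be an infinite cubic graph in which $|\partial X|\ge3$ for all finite nonempty $X$, and let $P$ dominate $G$.
\begin{enumerate}
\item[(a)] There is a window for $P$.
\item[(b)] Suppose that $G$ has no 4-cycle, and let $Q$ be a double ray disjoint from $P$. If neither the two left tails nor the two right tails can be separated by a finite set, then there is a window for $\{P,Q\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may reroute freely, since this preserves the hypotheses and the existence of a window.
It suffices to find a pivot.
Indeed, if a pivot $R$ for $H$ has inner vertices, then its two end edges do not separate them from $H$, since the separated part could be neither finite nor infinite.
So Lemma \ref{lem:pivot}(b) applies until the pivot is a single edge, and then Lemma \ref{lem:pivot}(a) gives a window.
For the same reason, each vertex off the strands has three internally disjoint paths to the strands.

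(a) After rerouting along a chord if necessary, some vertex lies off $P$.
Take its three paths to $P$, and let $H$ consist of $P$ and the two outer paths, oriented forwards.
The middle path is a pivot.

(b) We may assume that an edge of $P$ lies in a cycle of $G-Q$.
Up to exchanging $P$ and $Q$, this holds if some vertex is off the strands or some strand has a chord.
Otherwise the remaining edges match $V(P)$ to $V(Q)$.
As there is no 4-cycle, two of them cross, and rerouting through these two leaves a vertex off the strands.

Let $B$ be the block of $G-Q$ containing this edge.
Call a vertex of $B$ an {\em exit} if it has an edge outside $B\cup P$.
Such an edge ends on $Q$ or is a cut-edge of $G-Q$.
Hence the exits have disjoint paths to $Q$, called {\em legs}, which otherwise avoid $B\cup P$.
Since $Q$ dominates $G$, if $B$ has finitely many exits then $B$ is finite.

Suppose that there are three exits.
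Take a finite 2-connected subgraph of $B$ that contains them and meets $P$ in a nontrivial subpath, and give it a bipolar orientation extending this subpath.
Order the three legs along $Q$.
Orient the first away from $Q$ and the third towards $Q$.
By $(\ast)$, the second leg is a pivot.

If there is at most one exit, then $B$ is a triangle or Theorem \ref{thm:COY} applies to $B$ and the ends $x,y$ of $P\cap B$.
Either way we obtain a window.

Finally, suppose that there are exactly two exits $d,d'$, where the leg of $d$ meets $Q$ first.
Give $B$ a bipolar orientation from $x$ to $y$ and fix a topological order.
Consider directed paths from a vertex of outdegree two to a vertex of indegree two whose inner vertices are all exits.
Choose such a path $R$, from $u$ to $v$, with $u$ and $v$ as close as possible in the order.
Let $B'$ be obtained by deleting the edges and inner vertices of $R$; it is still bipolar.
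If $B'$ has a directed $u$--$v$ path, then by the choice of $R$ all its inner vertices are exits.
Together with $R$ it forms a cycle on at most four vertices, hence a triangle, and two reroutings differ in length by one.

So $B'$ has no directed path between $u$ and $v$.
Then $B'$ has no cut-edge, for $R$ would join its two sides, and every vertex on one side reaches every vertex on the other.
Reroute $P$ along a directed path of $B'$.
Choose an edge $f$ of $R$, between $d$ and $d'$ if both lie on $R$.
Orient the legs and the edges of $R-f$ so that they form a path from $Q$ through $d$ into $B'$ and a path from $B'$ through $d'$ to $Q$.
By $(\ast)$, $f$ is a pivot.
\end{proof}

\begin{lemma}\label{lem:ladder}
Let $W_i$ $(i\in\mathbb Z)$ be disjoint windows of bounded size for $\{P,Q\}$, occurring in this order on both strands.
Suppose that the part of each strand from the start of $W_i$ to the end of $W_j$ has length at most $f(j+1)-f(i-1)$ whenever $i\le j$, where $f(j)/j$ has a finite limit as $j\to\infty$.
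Then the graph is $K$-rich.
\end{lemma}

\begin{proof}
Choose a $P$--$Q$ path, called a {\em rung}, in each window.
Properly 2-colour $P$ and $Q$, and let the {\em class} of a rung be its length plus the colours of its ends, modulo two.
Two rungs of the same class close an even cycle.
After shifting indices, we can fix a rung of nonpositive index in each class that occurs.
So for every $j>0$, the rung in $W_j$ closes an even cycle $Y_j$ with one of these fixed rungs.

Fix a large constant $M$ and let $m\to\infty$.
We have $|Y_{m+1}|=O(m)$ and $|Y_{Mm}|\ge Mm$, while $|Y_j|$ and $|Y_{j+1}|$ differ by $o(m)$ for $m<j<Mm$.
All these cycles pass through $W_1,\dots,W_m$, which give a run of $\Omega(m)$ even increments of size $O(m)$.
So all even lengths from $O(m)$ to $Mm-O(m)$ occur, with implied constants independent of $M$.
\end{proof}

\section{Trees attached to a cycle}\label{sec:trees}

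\noindent
In this section, $Z$ is a cycle in a finite 3-connected cubic graph $G$.
The {\em feet} of a subgraph of $G-E(Z)$ are its vertices on $Z$.
An {\em ear} or a {\em tripod} is a tree in $G-E(Z)$ with two or three leaves, respectively, all of which are feet.
An {\em $h$-pole} is a connected subgraph of $G-E(Z)$ with three feet, any two of which are joined in it by some path of length at least $h$.
Let $t(h)$ be the maximum number of disjoint $h$-poles.
The {\em height} of a vertex is its distance from $Z$, and $b(h)$ is the maximum number of edge-disjoint paths from $Z$ to vertices of height at least $h$.

We use the bound on important cuts, which originates in work of Marx \cite{Marx}.

\begin{theorem}[see {\cite[Section 8.2]{Cygan}}]\label{thm:imp}
Let $U$ be a set of vertices of a finite graph, let $y\notin U$, and let $j\ge0$.
There are at most $4^j$ sets, each disjoint from $U$ and left by at most $j$ edges, such that every connected set $X\ni y$ with $X\cap U=\emptyset$ and $|\partial X|\le j$ lies in one of them.
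\end{theorem}

\begin{lemma}\label{lem:pack}
Let $Z\subseteq H\subseteq G$, and let $Y$ be a set of centres of tripods in $H$.
If $|X\cap Y|\le2|\partial_HX|$ for all $X\subseteq V(H)\setminus V(Z)$, then $H$ has $\Omega(|Y|)$ disjoint tripods with centres in $Y$.
\end{lemma}

\begin{proof}
Select each vertex of $Y$ independently with a small constant probability $p$.
Discard a selected vertex $y$ if, for some $j\ge3$, one of the sets given by Theorem \ref{thm:imp} for $y$ and $U=V(Z)$ contains $\lfloor j/3\rfloor$ other selected vertices.
This has probability at most $\sum_{j\ge3}4^j2^{2j}p^{\lfloor j/3\rfloor}\le1/2$.
The remaining set $Y'$ satisfies $|\partial_HX|\ge3|X\cap Y'|$ for every connected $X$ disjoint from $Z$, and hence for every $X$ disjoint from $Z$.
By the max-flow min-cut theorem there are edge-disjoint paths to $Z$, three from each vertex of $Y'$.
By the degree bound they form disjoint tripods.
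\end{proof}

Let $\Phi$ be a forest in $G-E(Z)$ whose set of leaves is $V(Z)$.
Its {\em nodes} are its vertices of degree one or three, and its {\em sides} are the paths into which the nodes divide it.
For a side $S$, let $H_S$ be the union of $S$ and all bridges of $Z\cup\Phi$ attached only to $S$.
We call $\Phi$ {\em tight} if every side $S$ is a shortest path in $H_S$.

\begin{lemma}\label{lem:poles}
For $h\ge1$ we have $b(h)=O(t(h))$, and a tight forest has $O(t(h))$ sides of length at least $5h$.
\end{lemma}

\begin{proof}
For the first assertion, apply Lemma \ref{lem:pack} to $H=G$ and the at least $b(h)/3$ far ends of the paths.

Let $S$ be a side of length at least $5h$.
Call a vertex of $S$ {\em open} if it lies in a bridge that also attaches to another side.
We claim that some open vertex $y_S$ is joined to each end of $S$ by a path of length at least $h$ in $H_S$.
We may assume that no vertex at distance at least $h$ along $S$ from both ends is open.
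Since $G$ is 3-edge-connected, this middle part of $S$ contains at most one cut-edge of $H_S$.
So some 2-connected block of $H_S$ meets $S$ in a path $S[a,a']$ of length at least $h$.
Again by 3-edge-connectivity, this path has an open vertex $y_S$, which differs from $a$ and $a'$.
The block has a $y_S$--$a$ path through $a'$ and a $y_S$--$a'$ path through $a$.
By tightness both have length at least $h$, proving the claim.

Choose a path through a bridge from each $y_S$ to another side.
We can keep a third of the long sides so that no chosen path of a kept side ends on a kept side.
Let $H$ be the union of $Z$, $\Phi$ and the paths of the kept sides, and let $Y$ be the set of their vertices $y_S$.
Each $y_S\in Y$ is the centre of a tripod in $H$: continue the chosen path in $\Phi$ away from $S$ to a leaf, and continue $S$ at both ends to leaves, avoiding the branch just used.
A component of $\Phi[X]$ that avoids $Z$ and is left by $j$ edges of $\Phi$ meets at most $2j$ sides, so Lemma \ref{lem:pack} applies.
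A tripod of $H$ centred at $y_S$ contains $S$, and adding $H_S$ turns it into an $h$-pole.
These poles are disjoint.
\end{proof}

The next lemma shows that trees which join $Z$ to itself in many different ways force the conclusion of Theorem \ref{thm:main}.
Its proof uses two results on clique minors.

\begin{theorem}[Plotkin, Rao and Smith \cite{PRS}]\label{thm:PRS}
For positive integers $a$ and $q$, every $N$-vertex graph has either a $K_q$-minor with branch sets of radius $O(a\log N)$, or a set of $O(N/a+aq^2\log N)$ vertices whose removal leaves components of order at most $2N/3$.
\end{theorem}

\begin{theorem}[Robertson and Seymour {\cite[(5.3)]{RS}}]\label{thm:RS}
Let $T$ be a set of eight vertices in a graph with twelve disjoint, connected and pairwise adjacent subgraphs.
Suppose that no separation $(A,B)$ of order less than eight has $T\subseteq A$ and one of these subgraphs inside $B\setminus A$.
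Then any pairing of $T$ is realized by four disjoint paths.
\end{theorem}

\begin{lemma}\label{lem:thick}
There are absolute constants $\delta>0$ and $C_0$ such that the following holds when $\lambda$ is large in terms of $K$.
Let $e\notin E(Z)$, and partition $V(Z)$ into $N_0$ subpaths of $Z$, called {\em arcs}, with at most $\lambda$ vertices each.
Suppose that there are $m\ge\lambda^{1-\delta}N_0$ disjoint ears and tripods, no two of which meet the same set of arcs, and that $t(\lambda^{1+\delta})\le m/C_0$.
Then $G-e$ is $K$-rich.
\end{lemma}

\begin{proof}
Discard the at most $N_0$ given trees that meet only one arc.
Choose $\Phi\subseteq G-E(Z)$ with the fewest edges such that any two vertices of $Z$ connected in $G-E(Z)$ are connected in $\Phi$, and $\Phi$ contains disjoint ears and tripods with the same sets of feet as the given ones.
Call these trees {\em special}.
By minimality, $\Phi$ is a tight forest with leaf set $V(Z)$.
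It has at most $2|Z|\le2\lambda^\delta m$ nodes.

Put $k=400\lambda^\delta$.
Delete every side that contains $e$ or has length at least $5\lambda^{1+\delta}$.
Then, while some component has more than $3k$ nodes, delete a side that splits it into two parts with at least $k$ nodes each.
By Lemma \ref{lem:poles}, at most $m/100$ sides are deleted in total if $C_0$ is large.
A {\em cell} is a remaining component with at least two feet.
Choose one foot, called a {\em key}, of each special tree that survives.

A {\em unit} is a subpath of $Z$ between consecutive keys which lies in one arc, has length at most $k$, and whose interior does not contain the whole nonempty set of feet of a component incident with a deleted side.
These conditions exclude at most $N_0$, $m/400$ and $m/50$ subpaths, so there are at least $m/2$ units.
By 3-edge-connectivity and the choice of $\Phi$,
\begin{equation}\label{eq:unit}
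\text{for each subpath $J'$ of the interior of a unit, some cell has feet both in and outside $J'$.}
\end{equation}
The cells {\em of} a unit are those with a foot in it, and its {\em support} is the set of arcs that they meet.
A cell belongs to at most $6k$ units.

For a set $\mathcal S$ of arcs, let $u(\mathcal S)$ count the units with support in $\mathcal S$.
Put $d=\lambda^{1-\delta}/4$, and choose a minimal nonempty $\mathcal S$ with $u(\mathcal S)\ge d(2|\mathcal S|-|\mathcal S|^{1-\delta})$.
Let $N=|\mathcal S|$ and $M=N^{20\delta}$.
Special trees meet distinct sets of arcs, so $u(\mathcal S)\le N^3$ and therefore $\lambda\le N^3$.
All exponents in expressions $M^{O(1)}$ below are absolute, and we take $\delta$ so small that these expressions are at most $N^{0.01}$.

Let $\Gamma$ be the bipartite multigraph on the arcs of $\mathcal S$ and the cells with all feet in these arcs, with one edge for each foot.
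Its degrees are at most $\lambda$, and each of its vertices represents at most $\lambda M$ vertices of $G$.
Disjoint paths and trees in $\Gamma$ lift to disjoint paths and trees in $G-e$.
If $\mathcal S$ is split into parts of sizes $x\le N/2$ and $N-x$, then by minimality at least $d(x^{1-\delta}+(N-x)^{1-\delta}-N^{1-\delta})\ge\delta dx^{1-\delta}$ of its units have a cell meeting both parts.
Hence
\begin{equation}\label{eq:exp}
|\partial_\Gamma X|\ge\lambda^{1-3\delta}x^{1-\delta}\quad\text{whenever $X\subseteq V(\Gamma)$ contains exactly $x\le N/2$ arcs.}
\end{equation}

\claim{1} Let $U\subseteq V(\Gamma)$ with $|U|\le N^{0.3}$.
Then $\Gamma-U$ has an induced subgraph $\Gamma'$ which misses at most $N^{0.31}$ arcs, contains all cells and the support of at least $dN/2$ units, and has the following property.
After deleting any $\frac14\lambda^{1-3\delta}y^{1-\delta}$ edges, any two sets of $y$ arcs in $\Gamma'$ are joined by a path of length at most $M$.

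\pfclaim{1}
Among the sets $X\supseteq U$ containing at most $N/2$ arcs, choose one minimizing $|\partial X|$, and let $\Gamma'=\Gamma-X$.
As $|\partial X|\le\lambda|U|$, \eqref{eq:exp} shows that $X$ has at most $N^{0.31}$ arcs.
So at most $2\lambda N^{0.31}$ cells are in or adjacent to $X$, and at most $12k\lambda N^{0.31}\le dN/2$ units are lost.

Let $Y\subseteq V(\Gamma')$ contain at most half of the arcs of $\Gamma'$.
Then $|\partial_{\Gamma'}Y|\ge|\partial_\Gamma Y|/2$.
This follows from the choice of $X$ if $X\cup Y$ has at most $N/2$ arcs, and from $|\partial X|\le|\partial_\Gamma Y|/2$ otherwise.
So after the deletion, as long as a ball around one of the given sets has at most half of the arcs, two more steps multiply its number of arcs by at least $1+N^{-10\delta}/4$.
The two balls of radius $M/2$ therefore meet. $\Box$

\medskip

Contract every cell of $\Gamma$ into an adjacent arc.
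The resulting graph has $N$ vertices and degrees at most $3k\lambda$, so by \eqref{eq:exp} any separator as in Theorem \ref{thm:PRS} has size $\Omega(N^{1-13\delta})$.
Taking $a=N^{15\delta}$, we obtain a clique minor in $\Gamma$ with $N^{1/3}$ branch sets.
Each is spanned by a tree of radius at most $M$ about an arc, its {\em centre}.

We now build disjoint subgraphs of $\Gamma$ in $N^{1/4}$ rounds.
Each round uses $M^{O(1)}$ vertices and names $M^{O(1)}$ new branch sets as its {\em targets}.
In a round, apply Claim 1 with $U$ the set of vertices already used.
Some arc $I$ has at least $d/2$ of the units retained in $\Gamma'$.
With $w=\lambda^{0.99}$, we can partition $I$ into consecutive subpaths $I_1,\dots,I_5$, each containing $w$ disjoint retained units, so that $I_2\cup I_3\cup I_4$ has $O(w\lambda^\delta)$ vertices.
Let $\Gamma''$ be obtained from $\Gamma'$ by splitting $I$ into the four vertices $I_1,I_2,I_4,I_5$ and dropping the edges at $I_3$.
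The round uses $I$ and the following two collections.

(i) Let $z$ be one of the four new vertices, and let $X$ be a set of at most seven other vertices of $\Gamma''$.
The keys in $z$ belong to $w$ special trees with distinct sets of arcs, so $z$ reaches $\lambda^{0.1}$ arcs in two steps in $\Gamma''-X$.
Also, $\Gamma''-X$ contains more than $2\lambda^{0.1}$ centres of branch sets that avoid $I$ and are not earlier targets.
Apply Claim 1 eight times with $y=\lambda^{0.1}$, deleting the edges at $I$ and $X$.
We get paths of length at most $M+2$ in $\Gamma''-X$ from $z$ to eight such centres, and we make their branch sets targets.
For each $z$, do this first with $X=\emptyset$, and then recursively with $X$ enlarged by each vertex other than $z$ of the eight paths, as long as $|X|\le7$.
In the end, every set of at most seven vertices other than $z$ is avoided by one of the chosen families of eight paths.
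If necessary, name further such branch sets so that there are at least twelve targets.

(ii) Fix a retained unit $J\subseteq I_3$.
For each power of two $g\le w/2$, mark two keys of retained units in $I_3$ whose distance along $I$ is between $g$ and $O(g\lambda^\delta)$; they exist by averaging.
Take every cell with a foot in $J$ or at a marked key.
For each such cell that meets an arc $I'\ne I$, choose one such $I'$ and take a path in $\Gamma'$ of length at most $M$ from $I'$ to $I$ that uses no edge at $I_2\cup I_3\cup I_4$.
It exists by Claim 1 with $y=1$.

The vertices used in a round meet targets of only $M^{O(1)}$ other rounds.
So we can keep $p\ge N^{1/4}/M^{O(1)}$ rounds such that none of them uses a vertex in a target of another.
Call a branch set {\em free} if it is not a target and contains no used vertex.
Most branch sets are free, and each free set chosen below is a new one.

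\claim{2} For a kept round and free sets $F_1,F_2,F_4,F_5$, there are disjoint paths of length $M^{O(1)}$ from $I_j$ to $F_j$ $(j=1,2,4,5)$ whose inner vertices lie in the paths from (i) and the targets of the round.

\pfclaim{2}
Contract each $F_j$ to a vertex.
Take the paths from (i), one edge between every two of the targets and the sets $F_j$, and in each target the tree paths from its centre to the ends of these edges.
This graph has $M^{O(1)}$ vertices.
Let $X$ be a set of at most seven vertices, and let $z\notin X$ be one of the eight terminals $I_j,F_j$.
If $z=F_j$, then $z$ is adjacent to every trimmed target.
If $z=I_j$, then eight of its paths avoid $X$, and one of them ends in a trimmed target that avoids $X$ and is adjacent to all the others.
So Theorem \ref{thm:RS} applies. $\Box$

\medskip

Join $F_1$ to $F_4$ through a free set $F$, and $F_2$ to $F_5$ through a free set $F'$.
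In $G$ we obtain disjoint paths from $u_1$ to $u_4$ and from $u_2$ to $u_5$, where $u_j\in I_j$.
With $I[u_1,u_2]$ and $I[u_4,u_5]$ they form a cycle $O$.
Put $R=I[u_2,u_4]$, and let the {\em gadget} of the round be the union of $O$, $I$, and the cells and lifted paths from (ii).
The $p$ gadgets are disjoint.
Join each gadget to the next by a path, called a {\em link}, that leaves $O$ at a vertex $y$ in $F'$, passes through another free set, and enters the next gadget at a vertex $x$ in its set $F$.
At the two ends of the chain, choose $x$ in $F$ and $y$ in $F'$ arbitrarily on $O$.

\claim{3} The lengths of the $x$--$y$ paths in a gadget form an $(M^{O(1)},w)$-flexible set.

\pfclaim{3}
Orient both halves of $O$ from $x$ to $y$, and take one as the strand.
Then $R$ is a pivot.
Apply Lemma \ref{lem:pivot}(b) inside the gadget, to both halves at each step, for as long as possible.
This partitions $R$ into pivots $R'$, and the two end edges of each $R'$ separate its interior from $O$ and the rest of $R$.
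By (ii), the marked keys and the ends of $J$ are joined to $O$ without using edges of $R$, so they are division points of the partition.
By \eqref{eq:unit} and (ii), the pivots inside $J$ are then single edges.
The gadget has $M^{O(1)}$ vertices of degree three.
So by Lemma \ref{lem:pivot}(a), the number $2$ and twice the distance along $I$ between any two marked keys are sums of $M^{O(1)}$ differences of path lengths. $\Box$

\medskip

We close the chain through a tree of small radius, in the manner of \cite{V00}.
Lift one more free set to a tree, the {\em hub}, and join every link to the hub by a rung, using the free set of that link.
Gadgets, links, rungs and paths in the hub all have size at most $\Delta=\lambda M^{O(1)}$.
Let $P$ be the path along the chain that uses $R$ in each gadget, so each gadget contributes at least $w$ edges.
Properly 2-colour $P$ and the hub, and define the classes of rungs as in Lemma \ref{lem:ladder}.
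Either the first $p/2$ rungs have the same class, or two consecutive ones among them have different classes.
Use the first rung, or these two rungs, as left ends of cycles.

By Claim 3 and Lemma \ref{lem:sum}, any $j=\lambda^{0.01}M^{O(1)}$ gadgets give a run of $10\Delta$ even increments of size $O(j\Delta)$.
Moving the right rung one step at a time, we get even cycles through the same $j$ gadgets whose lengths go from $O(j\Delta)$ to at least $pw/3$ in steps of at most $10\Delta$.
Hence all even lengths from $O(j\Delta)$ to $pw/4$ occur.
Since $pw/(j\Delta)\ge N^{1/4}\lambda^{-0.02}M^{-O(1)}\ge N^{0.1}$, the graph $G-e$ is $K$-rich.
\end{proof}

\section{Long cycles in a counterexample}\label{sec:long}

\noindent
An {\em instance} consists of a 3-connected cubic graph $G$, an edge $e$ such that $G-e$ has no 4-cycle and is not $K$-rich, two edge sets $A$ and $F$ with $e\in F$, and a parity.
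A cycle is {\em feasible} if it contains $A$, avoids $F$, and has length of the given parity.
We write $L$ for the maximum length of a feasible cycle, and we require $|A|+|F|\le L^{0.1}$.
In this section, $Z$ is a feasible cycle in an instance, and $\varepsilon=\delta/10$.

\begin{lemma}\label{lem:tail}
There is $h_0=h_0(K)$ such that $t(h)\le Lh^{-\varepsilon}$ for all integers $h$ with $h_0\le h\le L$.
Consequently $b(h)=O(Lh^{-\varepsilon})$ in this range.
\end{lemma}

\begin{proof}
Suppose not, and let $h\le L$ be the largest violating integer.
Put $\lambda=\min\{h^{1-2\varepsilon},L^{0.8}\}$, partition $Z$ into $N_0\le2L/\lambda$ arcs with at most $\lambda$ vertices, and properly 2-colour each arc.
Take $t(h)$ disjoint $h$-poles, and fix three long paths in each.
Discard the $O(L^{0.9})$ poles that contain an edge of $F$ or have a foot on an arc incident with $A$.
The {\em type} of a pole with feet on three different arcs records these arcs and, for each pair of them, the length of the fixed path plus the colours of its ends, modulo two.

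We use two kinds of moves.
If a pole has two feet on one arc, replace the subpath between them by the long path.
Suppose instead that two poles have the same type.
Along any oriented cycle containing their three arcs, two of the arcs meet the two poles in the same order.
On these two arcs delete the subpaths between the feet, and add the two corresponding long paths.
The result is a single cycle, and the change in length is even.
Either move adds at least $h-2\lambda\ge h/2$ edges.

Take a maximal collection of moves whose poles meet pairwise disjoint sets of arcs.
They can be performed one after another, and after omitting at most one move of the first kind the result is feasible.
So there are at most $3L/h$ moves, and their arcs meet at most $9\lambda L/h\le9Lh^{-2\varepsilon}$ poles.
Every other pole meets three arcs, and at most eight of them meet the same three.
Thus there are $m\ge Lh^{-\varepsilon}/20$ disjoint tripods meeting distinct triples of arcs.

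If $\lambda=L^{0.8}$, this contradicts $m\le N_0^3$.
Otherwise $h^{1+\delta/2}\le\lambda^{1+\delta}\le L$, so the maximality of $h$ gives $t(\lambda^{1+\delta})\le m/C_0$.
Also $m\ge\lambda^{1-\delta}N_0$.
By Lemma \ref{lem:thick}, $G-e$ is $K$-rich, a contradiction.
The bound on $b(h)$ follows from Lemma \ref{lem:poles}.
\end{proof}

Fix an integer $T\ge10$ with $T^\varepsilon\ge66$.
A vertex $y$ of height $H\ge1$ is {\em stable} if it is the centre of a tripod inside $B=B(y,100TH)$.
If $y$ is unstable, then by Menger's theorem it lies in a connected set $\Omega\subseteq B\setminus V(Z)$ that is left by at most two edges of $G[B]$.
A {\em successor} of $y$ is a vertex of height $TH$ joined to $y$ by a path in $\Omega\cap B(y,10TH)$, for some such $\Omega$.

Every unstable vertex has a successor.
Indeed, $|\partial\Omega|\ge3$, so $\Omega$ reaches the boundary of $B$.
A path in $\Omega$ from $y$, stopped at distance $10TH$, has a vertex at distance at least $TH$ from the ends in $\Omega$ of the two edges.
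This vertex has height at least $TH$, so the path contains a vertex of height exactly $TH$.

\begin{lemma}\label{lem:climb}
Let $H\ge h_0$ and $T^jH\le L$.
At most $O_H(2^{-j}L)$ vertices $z\in Z$ admit a sequence $y_0,\dots,y_j$ in which $y_0$ has height $H$, $d(z,y_0)\le30H$, and each $y_{i+1}$ is a successor of $y_i$.
\end{lemma}

\begin{proof}
Put $H_i=T^iH$.
For each such $z$, form a walk from a shortest $z$--$y_0$ path followed by the paths defining the successors.
Its part up to $y_i$ lies in $B(y_i,100H_i)$.
Let $c_i$ be the largest number of these initial parts through one vertex, so $c_0=O_H(1)$.

Suppose that a walk passes through $v$ between $y_i$ and $y_{i+1}$.
The ball $B'=B(v,20TH_i)$ contains the walk up to $y_{i+1}$ and lies in $B(y_i,100TH_i)$.
The component of $\Omega\cap B'$ containing $v$ contains $y_i$, misses $Z$, and is left by at most two edges of $G[B']$.
So it lies in one of the 16 sets given by Theorem \ref{thm:imp} for $v$ in $G[B']$.
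Before reaching $y_i$, the walk must therefore use one of 32 edges that depend only on $v$ and $i$.
Hence $c_{i+1}\le33c_i$.

Every walk crosses a fixed cut of $b(H_j)$ edges.
By Lemma \ref{lem:tail}, there are at most $c_jb(H_j)=O_H(33^jT^{-\varepsilon j}L)$ walks.
\end{proof}

\section{Local limits of long cycles}\label{sec:limit}

\noindent
Fix a sequence of instances with graphs $G_n$ and $L_n\to\infty$.
Let $Z_n$ be oriented feasible cycles with $|Z_n|\ge\gamma L_n$ for a constant $\gamma>0$.
Root $(G_n,Z_n)$ at a uniformly random vertex of $Z_n$.
Along a subsequence, the distribution of the ball of each fixed radius about the root converges.
The limit $(G,Z,o)$, in the sense of Benjamini and Schramm \cite{BS}, is a random infinite connected cubic graph.
In it, $Z$ is a union of disjoint oriented double rays, called {\em lines}.
We write $(z_i)_{i\in\mathbb Z}$ for the line through $o=z_0$.

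The sets $A$ and $F$ are too small to be seen in the limit.
So almost surely every finite subgraph of $G$ occurs in $G_n-e_n$ for large $n$.
In particular $G$ has no 4-cycle and is not $K$-rich.
Also $|\partial X|\ge3$ for every finite nonempty $X$.

Give the vertices independent uniform labels.
An object is {\em invariant} if it is defined measurably from $G$, $Z$ and the labels, without reference to the root.
For example, from an invariant family of connected subgraphs of bounded size, we can greedily select an invariant maximal subfamily whose members are further apart than a given constant; we call this {\em thinning}.
We use the following standard facts (see \cite{AL} for background).

\begin{itemize}
\item[(E)] Moving the root along its line preserves the distribution, and whatever holds almost surely at the root holds almost surely at all vertices of $Z$.
So by the ergodic theorem, averages of an integrable invariant function converge along every line, and an invariant set that meets a line has positive density on it in both directions.
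This also applies to sets depending on a second line from a finite list invariantly attached to the first, as we see by adding a uniformly chosen member of the list to the structure.
\item[(T)] An event of probability $c$ that is determined by a ball about the root occurs at $(c+o(1))|Z_n|$ vertices of $Z_n$.
Any invariant choice made inside a bounded ball agrees, up to an arbitrarily small probability, with a choice determined by a larger labelled ball, and so can be imitated in $G_n$.
\end{itemize}

Two different lines are {\em $h$-partners} if they are joined by an ear of length at most $h$.

\begin{lemma}\label{lem:dominate}
Almost surely, every line dominates $G$.
\end{lemma}

\begin{proof}
We first show that if $P$ and $Q$ are $h$-partners, then each tail of $P$ has infinitely many ears of length at most $h$ to $Q$.
Otherwise, by symmetry, with positive probability $o$ is the last vertex on its line with such an ear to some other line.
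Then for every fixed $\lambda$, at least $cL_n$ vertices $z\in Z_n$ have an ear of length at most $h$ to a vertex $z'$, while no such ear joins the next $\lambda$ vertices after $z$ to a vertex within $\lambda$ steps of $z'$ along $Z_n$.
Here $c>0$ does not depend on $\lambda$.
When $Z_n$ is cut into arcs of $\lambda$ vertices, these ears join distinct ordered pairs of arcs.
So $c'L_n$ of them are disjoint and meet distinct sets of arcs, with $c'>0$ independent of $\lambda$.
For large $\lambda$, Lemmas \ref{lem:thick} and \ref{lem:tail} give a contradiction.

Let $X$ be finite.
Since $G$ is connected, it follows that a component of $G-X$ with a tail of one line has a tail of every line.
A component with no tail has only finitely many vertices of $Z$.
So if the lemma fails, then for some $R$, with positive probability $G-B(o,R)$ has an infinite component that misses $Z$.

In that case, for each fixed $h$, at least $cL_n$ vertices $z\in Z_n$ start a geodesic of length $h+R$ with this property: every path of length at most $h+R$ from a vertex of the geodesic to $Z_n$ meets $B(z,R)$.
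Now $c>0$ does not depend on $h$.
Each vertex $v$ of the geodesic has height at least $d(z,v)-R$.
If the geodesics from $z$ and $z'$ meet, then the latter visits $B(z,R)$, where heights are at most $R$, and so $d(z,z')\le3R$.
Hence $b(h)\ge c'L_n$ with $c'>0$ independent of $h$, contradicting Lemma \ref{lem:tail}.
\end{proof}

\begin{lemma}\label{lem:partners}
Almost surely, each line has finitely many $h$-partners for every $h$.
\end{lemma}

\begin{proof}
Suppose not.
By Lemmas \ref{lem:dominate} and \ref{lem:window}(a) and by (E), there are constants $h,s$ and $c>0$ such that with probability at least $c$ the root line has infinitely many $h$-partners and carries disjoint windows on at most $s$ vertices with density at least $2c$.
We choose further constants in the order $p,\beta,1/k,p',1/d,1/\lambda$, each small in terms of the earlier ones and $K$, and then let $n$ be large.

Cut $Z_n$ into arcs of $\lambda$ vertices, ignoring a remainder, and cut each arc into {\em pieces} of $\beta\lambda$ vertices.
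Call an arc {\em good} if it has $c\lambda$ disjoint windows on at most $s$ vertices between its first and last pieces, and $2d$ disjoint ears of length at most $h$ to $2d$ different other arcs, of which $d$ start in the first piece and $d$ in the last.
By (E) and (T), we can cut so that a proportion at least $c/2$ of the arcs are good.

Independently select each arc with probability $p$ and declare each piece a {\em hub} with probability $p'$.
A window or ear of a selected good arc is {\em clear} if no other selected arc and no hub comes within distance $2(s+h)$ of it, except for the piece in which the ear ends.
Each is clear with probability at least $0.99$, even if we condition on that piece being a hub.
So a selected good arc is {\em usable} with probability at least $1/2$, meaning that it has $c\lambda/2$ clear windows and, at each end, $k$ clear ears ending in hubs.
As $p'$ is small, in some outcome the number of usable arcs exceeds $k$ times the number of hubs.

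Build a simple graph on the hubs by letting each usable arc in turn add a new edge between a hub reached from its first piece and a hub reached from its last.
If some arc cannot do so, then $K_{k,k}$ is already present.
Either way we obtain a graph of average degree at least $k$.
Its edges correspond to paths between hubs which, together with their clear windows, are pairwise disjoint and meet the hubs in use only at their ends.
Discard the boundedly many windows of each path that meet its two ears.
By Lemma \ref{lem:sum}, each path can take all lengths $a,a+2,\dots,a+2c'\lambda$ for some $a\le C\lambda$, where $c'$ and $C$ depend only on $h,s,c$.
We may assume that $\beta\le c'/4$.

Give each hub a random proper 2-colouring.
Keep the edges for which $a$ plus the colours of the two ends is even and $a\in[a_0,a_0+\beta\lambda]$.
For some colouring and some $a_0$, the average degree is still $\Omega(\beta k/C)$.
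A cycle with $j$ kept edges yields cycles in $G_n-e_n$ of all even lengths in $[j(a_0+2\beta\lambda),j(a_0+c'\lambda)]$.
The intervals for $j$ and $j+2$ overlap once $j$ is large in terms of $C$ and $c'$.
Since $k$ is large, Theorem \ref{thm:LM} shows that $G_n-e_n$ is $K$-rich, a contradiction.
\end{proof}

We call the limit {\em taut} if almost surely no finite subpaths of one or two lines can be replaced by disjoint paths of smaller total length that join the same pairs of ends and avoid the rest of $Z$.

\begin{lemma}\label{lem:single}
In a taut limit, almost surely $Z$ is a single line and $d(z_i,z_j)=|i-j|$ for all $i,j$.
\end{lemma}

\begin{proof}
Suppose that there are several lines.
For some $h$ there are ears of length at most $h$ between different lines.
Thin them to mutual distance greater than $h$, and let $P,Q$ be lines joined by a remaining ear.
By Lemma \ref{lem:partners} and (E), the remaining $P$--$Q$ ears form a two-way infinite sequence along $P$.

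We claim that their ends on $Q$ are in monotone order.
Otherwise some three consecutive ears are not in monotone order.
By (E) there are infinitely many such triples spanning subpaths of bounded length on both lines, so two triples span disjoint subpaths on both lines.
Orient $Q$ so that these two triples have the same order on $P$ and $Q$.
Each triple contains two crossing ears.
Rerouting through the first crossing pair exchanges the strands, and rerouting through the second restores them.
This removes four paths of length greater than $h$ and adds four of length at most $h$, contradicting tautness.

So, with $Q$ suitably oriented, Lemma \ref{lem:window}(b) gives a window for $\{P,Q\}$, and we may enlarge it to contain a remaining ear.
Thin the windows of this kind, of some bounded size, so that they are disjoint.
They occur in the same order on $P$ and $Q$, and by (E) they have positive density on both.
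Lemma \ref{lem:ladder} applies, with $f(j)$ the sum of the positions at which the $j$th window starts on the two lines.
Thus $G$ is $K$-rich, a contradiction.

Hence there is one line.
By tautness no ear is shorter than the subpath of $Z$ between its feet, which gives the formula for distances.
\end{proof}

\begin{lemma}\label{lem:oneend}
In a taut limit, almost surely no finite set separates the two tails of $Z$.
\end{lemma}

\begin{proof}
Work on the event that the tails can be separated, and let $\kappa$ be the minimum size of an edge cut separating them.
By (E), for a suitable $R$ the vertices $z\in Z$ such that $B(z,R)$ contains a minimum cut have positive density.
Select an invariant subset so sparse that between any two selected vertices there is another such vertex, with the three balls disjoint.
Choose a minimum cut at each selected vertex.
These cuts are nested and divide $G$ into {\em slices} $D_i$ $(i\in\mathbb Z)$, which are finite by Lemma \ref{lem:dominate}.
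As $2\kappa=|\partial D_i|\ge3$, we have $\kappa\ge2$.

By Menger's theorem, each slice has $\kappa$ disjoint paths linking its two cuts.
All of them cross the intermediate cut, whose ball lies in the slice, so every slice is connected.
Concatenating the paths gives disjoint double rays $P,Q$, each using one edge of every chosen cut.

Let $X_i$ be one plus the maximum length of a path across $D_i$, and assign this value to the selected vertex preceding $D_i$.
We claim that the value at the root (taken as zero if it is not selected) has finite expectation.
A longest path across $D_i$ extends, inside $D_{i-1}\cup D_i\cup D_{i+1}$, to a path from the first vertex of $Z$ in $D_{i-1}$ to the last vertex of $Z$ in $D_{i+1}$.
Such detours can be used simultaneously for indices at least five apart.
Use them at those selected vertices whose label exceeds the labels of the four selected vertices on each side.
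If the expectation were infinite, the detours lying within some bounded distance of their selected vertices would already have expected length more than $2/\gamma$ per vertex of $Z$.
Imitate them in $G_n$ by (T), discarding those that conflict or meet $A\cup F$, and at most one more to preserve parity.
We obtain a feasible cycle longer than $L_n$, which is impossible.

The pairs of disjoint double rays that use one edge of each chosen cut form a closed subset of a product of finite sets, one for each slice.
By Lemma \ref{lem:window}(b), each pair has a window meeting $D_i$, and this window serves all pairs that agree with it on finitely many slices.
By compactness there is a least $s_i$ such that every pair has such a window on at most $s_i$ vertices.
By (E), for some $s$ there is an invariant set of indices $i$, of positive density and more than $2s$ apart, with $s_i\le s$.
Their windows for $\{P,Q\}$ are disjoint.
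Let $f(j)$ be the sum of the $X_i$ from index $0$ to the $j$th of these indices, taken with the usual sign for negative indices.
By (E), $f(j)/j$ has a finite limit, so Lemma \ref{lem:ladder} gives a contradiction.
\end{proof}

We now measure cycles on a coarse scale.
If $x_1,\dots,x_m$ are marked vertices in cyclic order on a cycle of $G_n$, their {\em coarse length} is $\sum_id(x_i,x_{i+1})$, with $x_{m+1}=x_1$.
Let $\Lambda\in[0,1]$ be the supremum of all $\sigma$ such that, along a subsequence, there are feasible cycles with $o(L_n)$ marks and coarse length at least $(\sigma-o(1))L_n$.
Marking every $m$th vertex of $Z_n$, with $m$ growing slowly, shows that every limit satisfies
\begin{equation}\label{eq:speed}
\Lambda\ge\gamma\limsup_{m\to\infty}\frac{\mathbb E\,d(z_0,z_m)}{m}.
\end{equation}

\begin{lemma}\label{lem:zero}
We have $\Lambda=0$. In particular, no limit is taut.
\end{lemma}

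\begin{proof}
The second assertion follows from the first by Lemma \ref{lem:single} and \eqref{eq:speed}.
Suppose that $\Lambda>0$, put $c=1/(2000T)$, and take marked cycles attaining some $\sigma>\Lambda/(1+c)$.
Let $Z_n$ be a shortest feasible cycle through the marks in their cyclic order, so $|Z_n|\ge(\sigma-o(1))L_n$.
Any limit is taut.
Otherwise (T) gives two disjoint shortenings by the same amount that avoid the marks and $A\cup F$, and using both preserves feasibility and the order of the marks.

By Lemma \ref{lem:single}, the function $\pi(y)=\lim_{m\to\infty}(d(y,z_{-m})-m)$ is well defined and satisfies $\pi(z_i)=i$.
It changes by at most one along each edge, so $\pi^{-1}(0)$ separates the tails of $Z$.
By Lemma \ref{lem:oneend} this set is infinite.
If $\pi(y)=0$ and $y$ has height $H$, then a nearest $z_i$ has $|i|\le H$, and so $d(o,y)\le2H$.
Thus such vertices $y$ exist with arbitrarily large height.

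Almost surely there is no infinite sequence of successors.
Indeed, some term of such a sequence would have height $H\ge h_0$ and distance at most $30H$ from $o$, and for each $H$ this has probability zero by Lemma \ref{lem:climb} and (T).
So, by taking successors, we find stable vertices $y$ of arbitrarily large height $H$ with $d(o,y)\le22H$.
Let the tripod at such a vertex have feet $z_i,z_j,z_k$, where $i<j<k$.
By the triangle inequality,
\[
\big(d(z_i,y)+d(y,z_j)-(j-i)\big)+\big(d(z_j,y)+d(y,z_k)-(k-j)\big)\ge2d(y,z_j)\ge2H.
\]
Put $r=200TH$.
Then $B(o,r)$ contains an ear through $y$ whose {\em gain}, the corresponding bracket above, is at least $r/(200T)$.

Fix $r_0$.
By (T), there is $r_1$ such that for large $n$, at least $0.9|Z_n|$ vertices $z\in Z_n$ have such an ear in $B(z,r)$ for some $r\in[r_0,r_1]$.
We may also require that $B(z,3r_1)$ avoids $A\cup F$ and meets $Z_n$ in a single geodesic path.
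Choose disjoint balls $B(z,r)$ greedily, largest first.
Their triples cover all these vertices, and each triple contains at most $6r+1$ vertices of $Z_n$.
So the chosen radii sum to at least $|Z_n|/10$.

Reroute $Z_n$ along all chosen ears, omitting one if parity requires it.
Mark the feet and the vertex $y$ of each ear used, and every $r_0$th vertex of $Z_n$ that remains on the cycle.
This gives a feasible cycle with $O(L_n/r_0)$ marks and coarse length at least $(1+c-o(1))|Z_n|$.
Letting $r_0$ grow slowly, we obtain $\Lambda\ge(1+c)\sigma$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\noindent
We apply Lemma \ref{lem:zero} twice: first to find a subgraph that makes fine adjustments, and then to shrink a cycle through this subgraph.

\medskip

\noindent{\bf Theorem \ref{thm:main}.}
{\em Let $G$ be a 3-connected cubic graph whose order is sufficiently large in terms of $K$, and let $e\in E(G)$.
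If $G-e$ has no 4-cycle, then $G-e$ is $K$-rich.}

\begin{proof}
Suppose that there are counterexamples $(G_n,e_n)$ whose orders tend to infinity.
Let $Z_n$ be a longest cycle of $G_n-e_n$.
This graph is 2-connected and its diameter tends to infinity, so $|Z_n|\to\infty$.
Form instances with $A=\emptyset$, $F=\{e_n\}$ and the parity of $|Z_n|$, and take a limit $(G,Z,o)$.

\claim{1} Almost surely, no finite set separates the tails of the root line.

\pfclaim{1}
Otherwise, by (E), with positive probability there is $R$ such that for a set of indices $i$ of positive density, $B(z_i,R)$ separates $\{z_j:j<i-R'\}$ from $\{z_j:j>i+R'\}$ for some fixed $R'$.
Each vertex lies in boundedly many of these balls, so $d(z_0,z_m)$ grows linearly in $m$.
This contradicts \eqref{eq:speed} and Lemma \ref{lem:zero}. $\Box$

\claim{2} For every $g$ there is a finite subgraph $W$ of $G$ with vertices $x,y$ such that arbitrarily long even cycles meet $W$ in exactly an $x$--$y$ path, and rerouting this path in $W$ gives a run of $g$ even increments.

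\pfclaim{2}
By Lemmas \ref{lem:dominate} and \ref{lem:window}(a), the root line has a window.
If $G$ is not bipartite, we can enlarge the window to contain an odd cycle and two disjoint paths from it to the line, so that it has an odd increment.
By (E) there are infinitely many disjoint such windows of bounded size.
Let $W$ consist of sufficiently many of them and a subpath of the line, from $x$ to $y$, passing through them.
By Claim 1, arbitrarily long subpaths of the line can be closed into cycles by paths avoiding $W$.
If such a cycle is odd, then $G$ is not bipartite and we correct the parity inside $W$.
The run is given by Lemma \ref{lem:sum}. $\Box$

\medskip

Passing to a subsequence, we therefore find in $G_n-e_n$ a subgraph $W_n$ as in Claim 2 with $g=g_n\to\infty$, and an even cycle through it of length at least $(10|V(W_n)|)^{10}$.
Form new instances as follows.
Let $A$ be the edge set of the path in which this cycle meets $W_n$.
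Let $F$ consist of $e_n$, the edges of $W_n$ outside $A$, and all edges incident with vertices of $W_n$ off this path.
Let the parity be even.
Then there is $a_n=o(L_n)$ such that every feasible cycle, of length $\ell$ say, yields cycles of the even lengths $\ell+a_n+2i$ for $0\le i<g_n$.

Suppose that, for a large $n$, every feasible cycle of length $\ell\ge L_n/(2K)$ is accompanied by a feasible cycle with length in $[\ell-g_n,\ell)$.
Descending from $L_n$, we then obtain all even lengths from $L_n/(2K)+o(L_n)$ to $L_n-o(L_n)$, and $G_n-e_n$ is $K$-rich.

So for all large $n$ there is a feasible cycle $Z_n'$ with $|Z_n'|\ge L_n/(2K)$ such that no feasible length lies in $[|Z_n'|-g_n,|Z_n'|)$.
A limit of the cycles $Z_n'$ is taut, since otherwise two disjoint shortenings by the same bounded amount would produce such a length.
This contradicts Lemma \ref{lem:zero} for the new instances.
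\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
Either $G-e$ has a 4-cycle, or it is $4$-rich by Theorem \ref{thm:main}.
In both cases it has a cycle whose length is a power of two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Let $G$ be a cubic counterexample, and let $X$ be a minimal nonempty set with $|\partial X|\le2$.
If $\partial X=\emptyset$, then $G[X]$ is 3-edge-connected.
Otherwise, by minimality, $\partial X$ consists of two edges whose ends $a,b$ in $X$ are distinct and nonadjacent, and $G[X]+ab$ is a 3-edge-connected cubic graph.
A 3-edge-connected cubic graph is 3-connected, so Theorem \ref{thm:power} gives $|X|<n_0$ in both cases.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\noindent
The last proof shows that Conjecture \ref{conj:EG} holds for all cubic graphs provided that each of the finitely many 3-connected cubic graphs on fewer than $n_0$ vertices still has a cycle of length a power of two after any one edge is deleted.
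An explicit bound on $n_0$ would therefore be of interest, although we do not expect our method to give one within the reach of a computer search.

We used the degree three repeatedly, to turn edge-disjoint paths into disjoint paths.
It seems likely that any bound on the degrees is enough.

\begin{conjecture}
For all $\Delta$ and $K$, every sufficiently large 3-connected graph with maximum degree at most $\Delta$ and no 4-cycle is $K$-rich.
\end{conjecture}

Theorem \ref{thm:main} gives no rate at which $K$ may grow with the order of the graph.
We believe that the true rate is polynomial.

\begin{conjecture}
There is $c>0$ such that, for all large $n$, every 3-connected cubic graph on $n$ vertices with no 4-cycle is $n^c$-rich.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{AL} D. Aldous and R. Lyons, Processes on unimodular random networks, {\em Electron. J. Probab.} 12 (2007), 1454--1508.

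\bibitem{BS} I. Benjamini and O. Schramm, Recurrence of distributional limits of finite planar graphs, {\em Electron. J. Probab.} 6 (2001), no. 23.

\bibitem{BV} J. A. Bondy and A. Vince, Cycles in a graph whose lengths differ by one or two, {\em J. Graph Theory} 27 (1998), 11--15.

\bibitem{Bur} M. C. Burkhart, Odd-ordered Cayley graphs satisfy Erd\H{o}s--Gy\'arf\'as, arXiv:2611.05060.

\bibitem{COY} S. Chiba, K. Ota and T. Yamashita, Minimum degree conditions for the existence of a sequence of cycles whose lengths differ by one or two, {\em J. Graph Theory} 103 (2023), 340--358.

\bibitem{Culus} J.-F. Culus, Power-of-two cycles in projective cubic graphs of large edge-width, arXiv:2610.26403.

\bibitem{Cygan} M. Cygan, F. V. Fomin, {\L}. Kowalik, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk and S. Saurabh, {\em Parameterized Algorithms}, Springer, 2015.

\bibitem{DD} G. Ducoffe and B. Dumitru, Towards a more structured search for Erd\H{o}s--Gy\'arf\'as counter-examples, arXiv:2609.28594.

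\bibitem{Erd} P. Erd\H{o}s, Some old and new problems in various branches of combinatorics, {\em Discrete Math.} 165/166 (1997), 227--231.

\bibitem{Fan} G. Fan, Distribution of cycle lengths in graphs, {\em J. Combin. Theory Ser. B} 84 (2002), 187--202.

\bibitem{GHLM} J. Gao, Q. Huo, C.-H. Liu and J. Ma, A unified proof of conjectures on cycle lengths in graphs, {\em Int. Math. Res. Not.} (2022), 7615--7653.

\bibitem{GS} Y. Gao and S. Shan, Erd\H{o}s--Gy\'arf\'as conjecture for $P_8$-free graphs, arXiv:2109.01277.

\bibitem{HK} C. C. Heckman and R. Krakovski, Erd\H{o}s--Gy\'arf\'as conjecture for cubic planar graphs, {\em Electron. J. Combin.} 20(2) (2013), P7.

\bibitem{LM} C.-H. Liu and J. Ma, Cycle lengths and minimum degree of graphs, {\em J. Combin. Theory Ser. B} 128 (2018), 66--95.

\bibitem{LiuMont} H. Liu and R. Montgomery, A solution to Erd\H{o}s and Hajnal's odd cycle problem, {\em J. Amer. Math. Soc.} 36 (2023), 1191--1234.

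\bibitem{LMZ} Y. Luo, J. Ma and Z. Zhao, Dean's conjecture and cycles modulo $k$, arXiv:2601.13552.

\bibitem{LyM} K. S. Lyngsie and M. Merker, Cycle lengths modulo $k$ in large 3-connected cubic graphs, {\em Adv. Comb.} (2021), Paper 3.

\bibitem{Marx} D. Marx, Parameterized graph separation problems, {\em Theoret. Comput. Sci.} 351 (2006), 394--406.

\bibitem{Mer} M. Merker, Gaps in the cycle spectrum of 3-connected cubic planar graphs, arXiv:1905.09101.

\bibitem{PRS} S. Plotkin, S. Rao and W. D. Smith, Shallow excluded minors and improved graph decompositions, in {\em Proc. 5th ACM--SIAM Symposium on Discrete Algorithms} (1994), 462--470.

\bibitem{RS} N. Robertson and P. D. Seymour, Graph minors. XIII. The disjoint paths problem, {\em J. Combin. Theory Ser. B} 63 (1995), 65--110.

\bibitem{SV} B. Sudakov and J. Verstra\"ete, Cycle lengths in sparse graphs, {\em Combinatorica} 28 (2008), 357--372.

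\bibitem{V00} J. Verstra\"ete, On arithmetic progressions of cycle lengths in graphs, {\em Combin. Probab. Comput.} 9 (2000), 369--373.

\bibitem{V05} J. Verstra\"ete, Unavoidable cycle lengths in graphs, {\em J. Graph Theory} 49 (2005), 151--167.

\end{thebibliography}

\end{document}
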